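# Every Stokes wave is unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth, non-flat, periodic, irrotational gravity wave is spectrally unstable, whatever its amplitude and whatever the depth. Its unstable spectrum always has infinitely many components. The same holds for every constant vorticity, provided the surface has no stagnation point and satisfies the Taylor sign condition. In particular, vorticity can suppress the Benjamin–Feir instability, as Chen and Nguyen proved, but their waves remain unstable. The proof uses no expansion in the amplitude and no computer algebra.

## 1. The result

### 1.1 Waves

We work in the frame of the wave, with $z=x+iy$, gravity $g>0$ and no surface tension. A *Stokes wave with vorticity* $\gamma\in\mathbb R$ consists of the following.

- A simple real-analytic curve $\Gamma$, invariant under $z\mapsto z+L$, which is not a horizontal line.
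- The fluid domain $\Omega$ below $\Gamma$, either infinitely deep or bounded by a flat bed disjoint from $\Gamma$.
- A steady Euler flow with velocity $u_1-iu_2=F(z)-\gamma y$. Here $F$ is $L$-periodic and holomorphic on $\overline\Omega$. It is real on the bed, or has a real limit $F_0$ as $y\to-\infty$.

We require that $\Gamma$ is a streamline on which the pressure $p$ is constant, and that
$$u\neq0\quad\text{and}\quad \partial_np<0\qquad\text{on }\Gamma. \tag{T}$$

The second inequality is the Taylor sign condition, the standard hypothesis for well-posedness. Condition (T) holds for all small-amplitude Stokes waves. **For $\gamma=0$ it holds automatically**, by Hopf's lemma applied to the harmonic stream function and the superharmonic pressure.

Smooth waves without surface stagnation are analytic (Lewy 1952; Kinderlehrer–Nirenberg 1977). We assume no symmetry or monotonicity. Overhanging profiles and critical layers are allowed. Since $\Gamma$ is not flat, $F$ is not constant.

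After reflecting $x\mapsto-x$ if necessary, which changes the sign of $\gamma$, a surface particle has a trajectory $Z(\tau)$ with $Z(\tau+T)=Z(\tau)+L$. A prime denotes $d/d\tau$. With $U=Z'$, Euler's equation on $\Gamma$ reads
$$U'+ig=iaU,\qquad a=-\partial_np/|U|>0. \tag{1.1}$$

### 1.2 The linearized problem

Perturb the wave, keeping its vorticity. Let $\varphi$ be the potential of the velocity perturbation, and $\chi$ its stream function, which vanishes on the bed or at infinite depth. Let $m/|U|$ be the normal displacement of the surface.

The linearized kinematic condition is $m_t+m'+\chi'=0$. The pressure perturbation is $-(\varphi_t+u\cdot\nabla\varphi+\gamma\chi)$, and on $\Gamma$ it must equal $am$.

Map $\Omega$ conformally onto a strip $-d<\operatorname{Im}w<0$, with $d\in(0,\infty]$, so that the period becomes $T$. Then $Z(\tau)$ goes to $\theta(\tau)$, where $\theta$ is an analytic diffeomorphism and $\theta(\tau)-\tau$ is periodic. On the surface $\chi=i\mathcal H\varphi$, where
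$$\mathcal He^{i\xi\theta}=\tanh(d\xi)\,e^{i\xi\theta}.$$
For $d=\infty$, read $\operatorname{sgn}\xi$ for $\tanh(d\xi)$. The linearized equations are therefore
$$m_t+m'+i(\mathcal H\varphi)'=0,\qquad \varphi_t+\varphi'+i\gamma\mathcal H\varphi+am=0. \tag{1.2}$$
For a graph, this is Chen and Nguyen's system for the good unknowns $(v_1,v_2)$, with $m=u_1v_1$ and $\varphi=v_2$.

We call $\lambda$ a *Bloch eigenvalue* if (1.2) has a nonzero smooth solution $e^{\lambda t}(m,\varphi)(\tau)$ with
$$(m,\varphi)(\tau+T)=e^{i\mu T}(m,\varphi)(\tau),\qquad \mu\in\mathbb R,\quad e^{i\mu T}\ne1.$$
Let $\Sigma$ be the closure of the set of Bloch eigenvalues.

> **Theorem.** Take any Stokes wave, of any amplitude, in finite or infinite depth, with any constant vorticity. Put $\ell=\int_0^T\sqrt a\,d\tau$ and fix $q\in(1,2)$. Then for infinitely many $n\in\mathbb N$ there is a Bloch eigenvalue $\lambda_n$ with
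> $$\operatorname{Re}\lambda_n\ge e^{-n^q},\qquad \operatorname{Im}\lambda_n=-(\pi n/\ell)^2+O(1).$$
> The growing modes can be chosen periodic, with period a multiple of $L$. Moreover, $\Sigma\cap\{\operatorname{Re}\lambda>0\}$ has infinitely many bounded connected components ("isolas").

### 1.3 Previous results and what is new

To my knowledge, all earlier unconditional instability theorems for these waves require small amplitude. The following account relies on the source paper and on memory.

- **Benjamin–Feir instability.** It was proved by Bridges–Mielke (1995) in sufficiently large finite depth and by Nguyen–Strauss (2023) in infinite depth. Berti–Maspero–Ventura described the full figure-eight. Chen–Su proved nonlinear instability in deep water.
- **High-frequency isolas.** These were computed by McLean and by Deconinck–Oliveras, and expanded formally by Creedon–Deconinck–Trichtchenko. The first isola was proved to exist by Hur–Yang for a range of depths, and by Berti–Maspero–Ventura in deep water.
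- **Higher isolas.** Berti–Corsi–Maspero–Ventura obtained the $n$-th isola for every $n\geq2$. They need finite depth outside an exceptional set, and amplitude below a threshold depending on $n$.
- **Transverse instability.** For small waves this is due to Creedon–Nguyen–Strauss and Jiao–Rodrigues–Sun–Yang.
- **Large amplitude.** There are numerical results (Longuet-Higgins; Tanaka; Deconinck–Dyachenko–Lushnikov–Semenova) and exchange-of-stability criteria at extrema of the energy (Saffman).
- **Constant vorticity.** Chen–Nguyen (2026) proved that small deep-water waves have no Benjamin–Feir instability when $\gamma>2/\sqrt3$, in their normalization. They left open whether these waves are stable.

The theorem answers this last question in the negative. It also removes the small-amplitude hypothesis, has no exceptional depth or vorticity, and produces infinitely many isolas for each *fixed* wave. It is a statement about linear instability, and it does not cover the extreme wave with a corner.

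### 1.4 Method

At frequency $\omega$, system (1.2) reduces to a Hill equation with error $e^{-c\omega}$. Any gap of that equation that is not extremely small produces an unstable eigenvalue (§2). If the gaps decay too fast, all solutions of the Hill equation are meromorphic in the whole plane (§3). We show that this is incompatible with the analytic continuation of Bernoulli's law (§§4–7).

Equation (1.1) is the form of Euler's equation used by S. Wu. The weights in §2 are of Agmon–Combes–Thomas type. Section 3 extends the meromorphy of finite-gap potentials (Its–Matveev), using a Fredholm determinant in the spirit of Segal–Wilson. Continuing Bernoulli's law as a complex ODE goes back to Lewy, and was used by Grant and Tanveer to study singularities.

From now on we choose units so that $\ell=\pi$ and $g=1$. The positive constants $c,C$ may depend on the wave.

## 2. Reduction to a Hill equation

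Put $\lambda=-i\omega$, so that $\operatorname{Re}\lambda=\operatorname{Im}\omega$. Let $D=-i\partial_\tau$ and $\mathcal H_s=1-s+s\mathcal H$ for $0\le s\le1$. On functions with Floquet exponent $\mu$, define
$$\mathcal A_s=\begin{pmatrix}D&iD\mathcal H_s\\-ia&D+\gamma\mathcal H_s\end{pmatrix}:H^1\times H^{3/2}\to L^2\times H^{1/2}.$$
Bloch eigenvalues correspond to eigenvalues $\omega$ of $\mathcal A_1$.

Each $\mathcal A_s$ is a relatively compact perturbation of $D$. It has compact resolvent, and its eigenfunctions are smooth by bootstrapping. If a circle contains no eigenvalue of any $\mathcal A_s$, the number of eigenvalues it encloses, counted with algebraic multiplicity, is independent of $s$.

### 2.1 The model $s=0$

The eigenvalue equation for $\mathcal A_0$ is the ODE
$$m'=i(\omega+a)m+(\omega-\gamma)\varphi,\qquad \varphi'=i(\omega-\gamma)\varphi-am. \tag{2.1}$$
Set
$$b=\int_0^\tau a,\qquad \sigma=\int_0^\tau\sqrt a,\qquad f=\frac{d\tau}{d\sigma}=a^{-1/2},\qquad k^2=\omega-\gamma .$$
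A dot denotes $d/d\sigma$. The function $f(\sigma)$ is positive and $\pi$-periodic, and $\dot b=1/f$. The substitution
$$(m,\varphi)=e^{i\omega\tau+i(b-\gamma\tau)/2}\,(f^{1/2}\eta,\ f^{-1/2}\psi)$$
gives
$$\dot\psi=v\psi-\eta,\qquad \dot\eta=-v\eta+k^2\psi,\qquad v=\frac{\dot f-i}{2f}-\frac{i\gamma f}2 . \tag{2.2}$$
Equivalently,
$$-\ddot\psi+Q\psi=k^2\psi,\qquad Q=\dot v+v^2. \tag{2.3}$$
For $k\neq0$, writing $\psi=\Psi_1+\Psi_2$ and $\eta=-ik(\Psi_1-\Psi_2)$ gives
$$\dot\Psi=\begin{pmatrix}ik&v\\v&-ik\end{pmatrix}\Psi . \tag{2.4}$$

Let $\Phi(\sigma,k)$ be the fundamental matrix of (2.4), with $\Phi(0,k)=I$. Put $M(k)=\Phi(\pi,k)$, $\Delta=\frac12\operatorname{tr}M$ and $\mathsf s=\operatorname{diag}(1,-1)$. Then $\det M=1$. One integration by parts in the Volterra equation gives the standard estimate
$$\Phi(\sigma,k)=e^{ik\sigma\mathsf s}+O\big(e^{\sigma|\operatorname{Im}k|}/|k|\big),\qquad 0\le\sigma\le\pi, \tag{2.5}$$
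uniformly over real translates of $v$.

Put $\vartheta=\frac12\int_0^T(a-\gamma)\,d\tau-\mu T$. As for any first-order Floquet problem, the eigenvalues of $\mathcal A_0$ are, with multiplicity, the zeros of
$$\mathcal D(\omega,\mu)=\Delta(k)-\cos(T\omega+\vartheta).$$

**Lemma 1.** *Suppose $\omega$ is an eigenvalue of $\mathcal A_s$, with $|\operatorname{Im}\omega|\le1$ and $E=\operatorname{Re}\omega$ large. Then $|\mathcal D(\omega,\mu)|\le Ce^{-cE}$, uniformly in $s$ and $\mu$.*

*Proof.* Use the basis $e^{ij\tau}$, where $j\in\mu+\frac{2\pi}T\mathbb Z$. We first show that
$$\mathcal H=\operatorname{sgn}D+\mathcal E,\qquad |\mathcal E_{lj}|\le Ce^{-c(|l|+|j|)}. \tag{2.6}$$
For $j>0$, expand $e^{ij\tau}=\sum_\xi c_{j\xi}e^{i\xi\theta}$, where
$$c_{j\xi}=\frac1T\int_0^Te^{ij\tau-i\xi\theta}\,\theta'\,d\tau .$$
Fix a small $\epsilon>0$. If $\xi\le\epsilon j$, shifting the contour upward gives $|c_{j\xi}|\le Ce^{-c(j+|\xi|)}$. If $\xi>\epsilon j$, then $|c_{j\xi}|\le1$ and $1-\tanh d\xi\le Ce^{-c(j+\xi)}$. Thus $(\mathcal H-1)e^{ij\tau}$ is holomorphic and $O(e^{-cj})$ in a fixed strip. The case $j<0$ is symmetric, and (2.6) follows.

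Normalize the eigenfunction by $\|m\|+\sqrt E\|\varphi\|=1$ in $L^2$. Let $\|\cdot\|_*$ be the $L^2$ norm with Fourier weight $\exp(\epsilon\min(|j-E|,E))$. For small $\epsilon$, Schur's test shows that $a$ and $\mathcal H_s$ are uniformly bounded in this norm.

Put $N_*=\|m\|_*+\sqrt E\|\varphi\|_*$, and let $\Pi$ project onto the frequencies $|j-E|>K\sqrt E$. The eigenvalue equations are
$$(D-\omega)m=-iD\mathcal H_s\varphi,\qquad (D-\omega)\varphi=iam-\gamma\mathcal H_s\varphi .$$
They imply $\|\Pi m\|_*+\sqrt E\|\Pi\varphi\|_*\le CN_*/K$. Fixing $K$ large, we obtain $N_*\le2e^{\epsilon K\sqrt E}$.

For $j<0$ the weight is $e^{\epsilon E}$ and $|j|\le|j-\omega|$. So the second equation bounds the negative-frequency part of $\varphi$ in $H^1$ by $Ce^{-\epsilon E}N_*$. By (2.6), $\mathcal E\varphi$ obeys the same bound. Hence $\|(\mathcal H_s-1)\varphi\|_{H^1}\le Ce^{-cE}$, and $X=(m,\varphi)$ solves (2.1) with error $O(e^{-cE})$ in $L^2$.

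By (2.5), the fundamental matrix $\Xi$ of (2.1) and its inverse are $O(\sqrt E)$ on $[0,T]$. Therefore $X(\tau)=\Xi(\tau)X(0)+O(e^{-cE})$. It follows that $|X(0)|\ge c/E$ and
$$(\Xi(T)-e^{i\mu T})X(0)=O(e^{-cE}).$$
So $\det(\Xi(T)-e^{i\mu T})=O(e^{-cE})$. This determinant is $\mathcal D$ times a factor bounded away from zero. ∎

### 2.2 Gaps produce instability

For real $\omega$, direct differentiation shows that (2.1) conserves
$$(\omega-\gamma)|m+i\varphi|^2-\omega|m|^2=-2k^3\big(|\Psi_1|^2-|\Psi_2|^2+O(1/k)|\Psi|^2\big).$$
So for large real $k$, the matrix $M(k)$ is conjugate, by a continuous matrix $I+O(1/k)$, to
$$\begin{pmatrix}\alpha_1&\alpha_2\\\bar\alpha_2&\bar\alpha_1\end{pmatrix},\qquad |\alpha_1|^2-|\alpha_2|^2=1,\qquad \alpha_1=e^{i\pi k}+O(1/k).$$
By the intermediate value theorem, there is $k_n=n+O(1/n)$ with $\alpha_1(k_n)$ real. Put $\delta_n=|\alpha_2(k_n)|$. Then $\delta_n\to0$, and
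$$\Delta(k_n)^2=1+\delta_n^2,\qquad \|M(k_n)-\Delta(k_n)I\|\le C\delta_n. \tag{2.7}$$

Sections 3–7 prove the following.

**Proposition 2.** *For every $q\in(1,2)$, we have $\delta_n>e^{-n^q}$ for infinitely many $n$.*

*Proof of the Theorem from Proposition 2.* Take such an $n$, and let $\omega_n=k_n^2+\gamma$. Choose $\mu$ so that $e^{i\mu T}\ne1$ is a root of unity and $T\omega_n+\vartheta=n\pi+o(\delta_n)$.

Write $\omega=\omega_n+\delta_n\zeta/T$ with $|\zeta|\le2$. Then $k-k_n=O(\delta_n/n)$. Since $\Delta^2-1=-\det(M-\Delta I)$, (2.7) gives $\Delta^2=1+\delta_n^2(1+o(1))$. Thus
$$(-1)^n\mathcal D=\tfrac12\delta_n^2\,\big(1+\zeta^2+o(1)\big).$$
By Rouché's theorem, the circle $|\zeta-i|=\frac12$ encloses an eigenvalue of $\mathcal A_0$. On this circle $|\mathcal D|\ge c\delta_n^2\gg e^{-cn^2}$, so by Lemma 1 no $\mathcal A_s$ has an eigenvalue on it. Hence it encloses an eigenvalue of $\mathcal A_1$, which satisfies $\operatorname{Im}\omega\ge\delta_n/2T$. Constants are absorbed because $q$ is arbitrary.

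It remains to separate these eigenvalues. For $|\operatorname{Im}\omega|\le1$ we have $\Delta=\cos\pi\sqrt E+o(1)$. By Lemma 1, the eigenvalues in this strip satisfy $\operatorname{Im}\omega\to0$ as $E\to\infty$.

Suppose in addition that $|E-(n+\frac12)^2|\le1$. Then an eigenvalue lies within $o(1)$ of a real zero of $\cos(T\omega+\vartheta)$. By Rouché's theorem and Lemma 1, a small fixed circle centered at that zero encloses exactly one eigenvalue of $\mathcal A_1$.

This eigenvalue is real, because the spectrum of $\mathcal A_1$ is invariant under conjugation. To see this, note that
$$\mathcal J=\begin{pmatrix}-\gamma D^{-1}&i\\-i&0\end{pmatrix}\qquad\text{and}\qquad \mathcal J\mathcal A_1=\begin{pmatrix}a-\gamma&iD\\-iD&D\mathcal H\end{pmatrix}$$
are both symmetric in $L^2(d\tau)$. If $\mathcal A_1X=\omega X$ with $X\neq0$, then $\mathcal JX\ne0$ is orthogonal to the range of $\mathcal A_1-\bar\omega$.

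So for large $n$, the unstable spectrum avoids the top and the two sides of the rectangle
$$(n-\tfrac12)^2\le\operatorname{Re}\omega\le(n+\tfrac12)^2,\qquad 0<\operatorname{Im}\omega\le\tfrac12 .$$
Infinitely many of these rectangles contain an unstable eigenvalue. ∎

**For the rest of the paper we assume, for a contradiction, that**
$$\delta_n\le e^{-n^q}\quad\text{for all large }n. \tag{$*$}$$

## 3. Small gaps force meromorphic continuation

A meromorphic function has *finite order* if it is a quotient of entire functions of finite order.

**Lemma 3.** *Under $(*)$, for every $k\in\mathbb C$, every solution of (2.3) extends to a meromorphic function of finite order on $\mathbb C$.*

*Proof.* Swapping $\Psi_1$ and $\Psi_2$ changes $k$ to $-k$. So we may put $k_{-n}=-k_n$ and use (2.7) for both signs of $n$.

Fix a large integer $N$, and use the indices $n=0$ and $|n|>N$. Around $0$, draw inner and outer circles of radii $N+\frac14$ and $N+\frac12$. Around each other index, use radii $\frac18$ and $\frac14$. Call the outer circles $C_n$. Let $\mathcal O$ be the complement of the open inner discs.

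**Step 1: Bloch solutions.** For a traceless matrix $X$ near $\mathsf s$, put
$$\mathcal N(X)=\tfrac12\Big(I+X\mathsf s/\sqrt{-\det X}\Big).$$
This matrix is near $I$, and its columns are eigenvectors of $X$. It is unchanged when $X$ is multiplied by a scalar near $1$.

For real $\sigma$, let $B(\sigma,k)=\Phi M\Phi^{-1}-\Delta I$. The matrix $\Phi M\Phi^{-1}$ is the monodromy based at $\sigma$. So (2.5) gives $B/(i\sin\pi k)=\mathsf s+O(1/k)$ on $\mathcal O$. Define
$$V(k)=\mathcal N\Big(\frac{B(0,k)}{i\sin\pi k}\Big)=I+O(1/k),\qquad Y(\sigma,k)=\Phi(\sigma,k)V(k)e^{-ik\sigma\mathsf s}.$$
The first column $\Psi$ of $\Phi V$ is an eigenvector of $B(\sigma,k)/(i\sin \pi k)$ with eigenvalue near $1$. Thus $\Psi_2=O(1/k)\Psi_1$ for all real $\sigma$, and $\dot\Psi_1=(ik+O(1/k))\Psi_1$. The second column is similar. Hence, for each real $\sigma$,
$$Y=I+O(1/k)\quad\text{on }\mathcal O. \tag{3.1}$$

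For $|n|>N$, the traceless matrix
$$X_n(k)=\frac{k-n}{i\sin\pi k}\cdot\frac{B(0,k)-B(0,k_n)}{k-k_n}$$
is holomorphic inside $C_n$. It equals $\mathsf s+O(1/n)$ there, by the maximum principle. Put $V_n=\mathcal N(X_n)$. By (2.7) and $(*)$, we have $V=V_n+O(e^{-|n|^q})$ between the two circles. Define
$$J_0=Ve^{-ik\sigma\mathsf s},\qquad J_n=e^{ik\sigma\mathsf s}V_n^{-1}Ve^{-ik\sigma\mathsf s}\quad(n\ne0).$$
These matrices are **entire in $\sigma$**, and
$$\|J_n^{\pm1}-I\|\le Ce^{-|n|^q+C(1+|n|)|\sigma|}. \tag{3.2}$$
For real $\sigma$, each $YJ_n^{-1}$ extends holomorphically inside $C_n$. In particular, $YJ_0^{-1}=\Phi$.

**Step 2: a Fredholm equation.** Let $[h]_n^+$ and $[h]_n^-$ be the parts of the Laurent series of $h$ on $C_n$ with nonnegative and negative powers of $k-n$. Consider the Hilbert space of matrix functions with squared norm $\sum_n2^{-|n|}\|h\|^2_{L^2(C_n)}$. On it define
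$$\mathcal K(\sigma)h=\sum_n\big[\,[hJ_n^{-1}]_n^+\,J_n\big]_n^- .$$
The $n$-th term is holomorphic outside the $n$-th inner circle, so it can be evaluated on every outer circle. Cauchy's formula and (3.1) give $Y=I+\sum_n[Y]_n^-$. Hence, for real $\sigma$,
$$(1-\mathcal K(\sigma))Y=I. \tag{3.3}$$

Expand $[hJ_n^{-1}]^+_n$ in powers $(k-n)^j$. This writes $\mathcal K=\sum_{n,j}\mathcal K_{nj}$, with each term of rank at most $4$. In each term, replace the last factor $J_n$ by $J_n-I$, and compute $[\,\cdot\,]_n^-$ as a Cauchy integral over the inner circle. By (3.2) and Young's inequality,
$$\|\mathcal K_{nj}\|\le Ae^{-c(j+|n|)},\qquad \log A=C(1+|\sigma|)^{q/(q-1)}.$$
So $\mathcal K$ is an entire family of trace-class operators, with singular values $s_l\le CAe^{-c\sqrt l}$.

Put $d(\sigma)=\det(1-\mathcal K(\sigma))$. For trace-class operators, both $|d|$ and $\|d\,(1-\mathcal K)^{-1}\|$ are at most $\prod_l(1+s_l)$ (Gohberg–Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, §IV.1 and Theorem V.5.1). Here that product is at most $\exp(C\log^3A)$.

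**Step 3: $d(0)\ne0$.** Suppose $h=\mathcal K(0)h$. Then $h$ extends holomorphically to the interior of $\mathcal O$. It is bounded outside the outer discs, and tends to $0$ along the imaginary axis.

Taking $[\,\cdot\,]_n^-$ of the equation shows that $h_n=[hJ_n^{-1}]_n^-$ satisfies $[h_nJ_n]_n^-=0$. That is,
$$h_n=-[h_n(J_n-I)]_n^-.$$
At $\sigma=0$, every $J_n-I$ has norm less than $1$, because $N$ is large. So $h_n=0$ for all $n$. It follows that $hV^{-1}$ extends to a bounded entire function, and Liouville's theorem gives $h=0$.

By (3.3), $d\,Y$ now extends to an entire function of $\sigma$ of finite order. So does $d\,\Phi=[d\,YJ_0^{-1}]_0^+$, uniformly for $|k|\le N$. Since $N$ is arbitrary, this proves the lemma for $k\ne0$. The fundamental matrix of (2.2) is entire in $k$, so Cauchy's formula on $|k|=1$ gives the case $k=0$. ∎

## 4. The function $f$ has a pole

The functions
$$\psi_\pm=f^{1/2}e^{i(\pm b-\gamma\tau)/2} \tag{4.1}$$
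have logarithmic derivatives $v+i/f$ and $v$, respectively. Substitution shows that $\psi_+$ solves (2.3) with $k^2=-\gamma$, and $\psi_-$ solves it with $k=0$. By Lemma 3,
$$\psi_-,\qquad e^{ib}=\psi_+/\psi_-,\qquad f=1/\dot b,\qquad e^{i\gamma\tau}=f/(\psi_+\psi_-)$$
are all meromorphic functions of $\sigma$ of finite order.

Choose the origin of $y$ so that Bernoulli's law on $\Gamma$ is $|U|^2=-2y$. Put
$$\beta=\gamma/2,\qquad W=\overline U,\qquad P=UW.$$
Then, for real $\tau$,
$$Z'=U,\qquad U'=-i+iaU,\qquad W'=i-iaW,\qquad F(Z)=W-\beta P. \tag{4.2}$$
Off the real axis, $W$ and $P$ denote the analytic continuations of these functions.

**Lemma 4.** *The function $f$ is not entire.*

*Proof.* **The function $f$ is not constant.** Otherwise $a$ is constant, and
$$U=1/a+re^{ia\tau},\qquad Z=Z_0+(\tau-ire^{ia\tau})/a .$$
Here $0<|r|<1/a$, since $\Gamma$ is simple, regular and not flat. So $\operatorname{Re}Z'>0$ on the closed upper half-plane, and $Z$ maps the upper half-plane conformally onto the region above $\Gamma$.

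By (4.2), $F(Z(\tau))$ is a Laurent polynomial in $e^{ia\tau}$. Thus $F$ extends holomorphically above $\Gamma$. After reflection in the bed, if there is one, $F$ is entire. By Picard's theorem, $Z$ takes some value at infinitely many points $\tau_j$. The formula for $Z$ shows that the numbers $e^{ia\tau_j}$ are distinct. So the Laurent polynomial is constant, and hence so is $F$. This is a contradiction.

Now suppose that $f$ is entire and not constant.

**The case $\gamma\ne0$.** The function $\tau=\int f\,d\sigma$ is entire and $e^{i\gamma\tau}$ has finite order. So $\tau$ is a polynomial. Then the periodic function $f$ is constant, a contradiction.

**The case $\gamma=0$.** Now
$$Q=\frac12\frac d{d\sigma}\frac{\dot f}f+\frac14\Big(\frac{\dot f}f\Big)^2-\frac1{4f^2}, \tag{4.3}$$
which is real on $\mathbb R$. By Lemma 3, $\Delta(k)$ can be computed along any horizontal line free of poles of $Q$. The standard expansion
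$$\Delta=\cos\pi k+\frac{\sin\pi k}{2k}\int Q+O(k^{-2})$$
then shows that the integral of $Q$ over one period is the same on all such lines.

Let $\sigma_j$ be the zeros of $f$ in the upper half-plane, modulo $\pi$. Put $r_j=\operatorname{Im}\sigma_j$ and $n(r)=\#\{j:r_j\le r\}$. Then $n(r)$ grows at most polynomially, and Hadamard's theorem gives
$$f=C\prod_j\big(1-e^{2i(\sigma_j-\sigma)}\big)\big(1-e^{2i(\sigma-\bar\sigma_j)}\big).$$
Put $S(r)=\sum_j(e^{2|r-r_j|}-1)^{-1}$. On the line $\operatorname{Im}\sigma=r>0$ we have
$$\dot f/f=-2i\,n(r)+O(S(r)),\qquad \log|f|\ge2\sum_{r_j<r}(r-r_j)-2S(r)-C. \tag{4.4}$$

Suppose there are infinitely many zeros. By polynomial growth, there is a sequence $R\to\infty$ with $n(4R)\le Cn(R)$. Delete from $[2R,3R]$ the points within $1/n(4R)$ of some $r_j\le4R$. This removes measure at most $2$, and the integral of $S$ over the remaining set is $O(n(R)\log R)$.

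So some $r\in[2R,3R]$ has $S(r)=o(n(R))$. On these lines, (4.3) and (4.4) give
$$\int Q=-\pi n(r)^2(1+o(1)).$$
This is unbounded, a contradiction.

Hence there are finitely many zeros, say $n\ge1$, and $Q\to-n^2$ as $r\to\infty$. Therefore $\Delta=\cos\pi\sqrt{k^2+n^2}$, and the spectrum of (2.3) is $[-n^2,\infty)$. Borg's theorem (Acta Math. 78, 1946) says that a real periodic potential with no spectral gaps is constant. So $Q\equiv-n^2$.

Thus $\psi_-=c_1e^{in\sigma}+c_2e^{-in\sigma}$. Since $f=|\psi_-|^2$ is not constant, $c_1c_2\ne0$. By (4.2),
$$\frac d{d\sigma}\big(Ue^{-ib}\big)=-i\psi_-^2,$$
which has nonzero mean. This is impossible, because $Ue^{-ib}$ is bounded on $\mathbb R$. ∎

## 5. The complexified free surface

Use $z=Z$ as the independent variable. Since $P'=i(U-W)$, (4.2) gives the Abel equation
$$PP_z=i(P-W^2),\qquad W=F(z)+\beta P. \tag{5.1}$$
Differentiating $W=F+\beta P$ gives
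$$aW=1+iF_zU-\beta(U-W),\qquad G:=aW^2=F+iF_zP+\beta W^2. \tag{5.2}$$
The difference $\delta=P_2-P_1$ of two solutions of (5.1) satisfies
$$\frac{\delta_z}{\delta}=i\Big(\frac{F^2}{P_1P_2}-\beta^2\Big)=i\Big(\frac1{U_1U_2}-\frac\beta{U_1}-\frac\beta{U_2}\Big). \tag{5.3}$$

Let $\mathcal R$ be the unbranched Riemann surface of all analytic continuations of $F$, with the zeros of $F$ removed. The vector field
$$P\partial_z+i(P-W^2)\partial_P$$
has no zeros on $\mathcal R\times\mathbb C$. Let $\mathcal L$ be its maximal connected complex integral curve containing the physical solution.

The projection $\mathcal L\to\mathcal R$ is locally biholomorphic where $P\ne0$, and locally two-to-one where $P=0$. The form $dt=dz/P$ is holomorphic and nowhere zero on $\mathcal L$, and
$$d\tau=W\,dt,\qquad d\sigma^2=G\,dt^2. \tag{5.4}$$
So $\sigma$ continues along every path in $\mathcal L\setminus\{G=0\}$. Since $f$ is meromorphic on $\mathbb C$, the identities $f(\sigma)=d\tau/d\sigma$ and $f(\sigma)^2a=1$ persist along such paths.

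Conversely, continue (4.2) along a path in the $\sigma$-plane that starts on $\mathbb R$ and avoids the zeros and poles of $f$. After a small perturbation, the path also avoids the zeros of $U$ and of $W-\beta P$. It then defines a continuation of $F$ and a path in $\mathcal L$.

A *branch* is a zero-free continuation of $F$ to a simply connected region. A *sheet* is a component of $\mathcal L$ over that region which is the graph of a holomorphic function $P$.

**Path lifting** (Painlevé's argument). Every polygonal path in $\mathcal R$ lifts to $\mathcal L$, from any starting point above its origin. Indeed, $|(P^2)_z|\le C(1+|P|^2)$ along the path. So a partial lift has a finite limit, and it continues along the local integral curve through that limit.

**Lemma 5.**

1. *No point of $\mathcal L$ has $G=0$ and $W\ne0$.*
2. *No sheet over a sector at infinity has $a\sim c_1z^{-1/2}$ and $U\sim c_2z^{1/2}$ with $c_1c_2\ne0$.*

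*Proof.* (1) At such a point $\tau$ is a local coordinate, and $a$ vanishes to some order $n\ge1$. Then $\sigma$ has a finite limit $\sigma_0$, and
$$|f|\asymp|\sigma-\sigma_0|^{-n/(n+2)}.$$
The exponent is not an integer, which contradicts meromorphy.

(2) We would have $f\sim c_3z^{1/4}$ and $\sigma_z=1/(fU)\sim c_4z^{-3/4}$. By Cauchy's estimates, $\dot f=f_z/\sigma_z$ tends to a nonzero constant in a smaller sector. The image of that sector under $\sigma$ contains arbitrarily large discs. This contradicts the periodicity of $f$. ∎

**Lemma 6.** *In infinite depth, there is no nonempty open subset of $\mathcal R$ over which $\mathcal L$ is a single graph.*

*Proof.* Suppose there is one. The projection has only countably many critical values, and lifts are unique along paths that avoid them. So every noncritical fiber is a single point. Hence there are no critical points, and $P$ is a zero-free holomorphic function on $\mathcal R$. On $\Omega\setminus\{F=0\}$ it is $L$-periodic.

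We claim that $|P|\ge\epsilon|F|^2$ there, for some $\epsilon>0$. The functions $F$ and $F_z$ are bounded on a uniform neighborhood of $\Omega$. Suppose that $|P(z_0)|<\epsilon|F(z_0)|^2$ with $\epsilon$ small. Use $P$ as the independent variable in (5.1), and move it radially to $0$. As long as $|z-z_0|\le\epsilon|F(z_0)|^2$, we have
$$|P-W^2|\ge\tfrac12|F(z_0)|^2,\qquad\text{so}\qquad |dz/dP|\le2\epsilon .$$
Thus $z$ stays in that disc, and we reach a point with $P=0$. This is a contradiction, and the claim follows.

The quotient $\Omega/L\mathbb Z$ is a punctured disc, with coordinate $e^{-2\pi iz/L}$. The bounded function $F^2/P$ extends holomorphically to the whole disc, so $P$ is meromorphic there. By (5.1),
$$P_z=-i\beta^2P+O(1).$$
This excludes poles at finite $z$. A pole of order $n\geq1$ at the puncture would give $2\pi n/L=-\beta^2$, which is also impossible.

So $P$ is holomorphic on the disc, with real boundary values $-2y$. It is therefore constant, and $\Gamma$ is flat. This is a contradiction. ∎

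In finite depth, with the bed at $y=y_0$, we use Schwarz reflection in place of Lemma 6:
$$\text{if $F$ is a branch, then so is }\ \overline{F(\bar z+2iy_0)}. \tag{5.5}$$

## 6. The contradiction when $\gamma=0$

Here $W=F\ne0$ on $\mathcal L$. By Lemma 5(1) and (5.2), the function
$$h=1-G/F=-iPF_z/F$$
never takes the value $1$ on $\mathcal L$.

### 6.1 Infinite depth

We have $F_0L=\int F\,dz=\int_0^T|U|^2d\tau>0$. As $y\to-\infty$, we have $F_z\sim c_1e^{-i\nu z}$ for some $\nu>0$ and $c_1\neq0$. Consider the part of $\mathcal L$ over a deep half-plane of the fluid.

*There is no sequence of points with $y\to-\infty$ and $P\to\infty$.* Suppose there is one. Note that $P_z=i+O(1/P)$.

- From a point with $|h|>1$, move straight down. While $|h|\ge1$, the function $P$ is large and grows at most linearly, whereas $F_z$ decays exponentially. So we reach $|h|=1$.
- From a point with $|h|<1$, move horizontally in the direction that increases $|\operatorname{Im}P|$. Then $P$ stays large and tends to infinity, so again we reach $|h|=1$.

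We obtain points $z_n$ with $\operatorname{Im}z_n\to-\infty$ and $|h|=1$, and hence $P\to\infty$. Along a subsequence, $h(z_n+z)\to h_0e^{-i\nu z}$ locally uniformly, with $|h_0|=1$. By Hurwitz's theorem, $h$ takes the value $1$. This is a contradiction.

*There is no sequence with $y\to-\infty$ and $P\to P_0\ne F_0^2$.* Otherwise use $P$ as the independent variable:
$$\frac{dz}{dP}=\frac P{i(P-F_0^2)+o(1)}.$$
Along a fixed path avoiding $F_0^2$, we can move $P$ to any prescribed large value, while $z$ moves a bounded distance. A diagonal sequence then contradicts the previous statement.

Thus $P\to F_0^2$ uniformly as $y\to-\infty$. Over a deep half-plane, $\mathcal L$ is therefore unbranched and is a union of sheets. By Lemma 6 there are at least two. By (5.3), their difference satisfies $\delta_z/\delta\to i/F_0^2$, so it grows exponentially as $y\to-\infty$. But $\delta\to0$, a contradiction.

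### 6.2 Finite depth

Let $\sigma_0$ be a pole of $f$, given by Lemma 4. Near it $b$ is holomorphic and $f=\psi_-^2e^{ib}$, so the pole has order at least $2$. Let $\sigma\to\sigma_0$ with $\arg(\sigma-\sigma_0)$ in any bounded interval. Then $\tau\sim c_1(\sigma-\sigma_0)^{-l}$ for some $l\ge1$, and integrating (4.2) gives
$$U\sim-i\tau,\qquad W\sim i\tau,\qquad Z\sim-i\tau^2/2.$$
This produces a branch with $F^2\sim-2iz$. By (5.5), there is also a branch with
$$F^2\sim+2iz .$$
In the variable $w=\log z$, this holds on half-strips $\{|\operatorname{Im}w|<K,\ \operatorname{Re}w>R_K\}$, with $K$ arbitrarily large.

On the reflected branch, put $P=iz\kappa$. Then
$$\kappa\kappa_w=-(\kappa^2-\kappa+2)+o(1),\qquad h=\kappa\big(\tfrac12+o(1)\big),$$
where the errors depend only on $w$. Let $\kappa_\pm=(1\pm i\sqrt7)/2$ be the roots of the quadratic. Lift the ray $w\to+\infty$ to $\mathcal L$.

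Suppose $\kappa$ has a finite limit point other than $\kappa_\pm$. Use $\kappa$ as the independent variable. Move it along a fixed path avoiding $\kappa_\pm$, and then over a small disc about $2$. Meanwhile $w$ changes by a bounded amount. By Rouché's theorem $h$ takes the value $1$, which is impossible.

So $\kappa$ tends to $\kappa_+$, $\kappa_-$ or $\infty$. If $\kappa\to\infty$, then $P_z\to i$ by (5.1), which forces $\kappa\to1$. Hence $\kappa\to\kappa_\pm$. By continuous dependence, the convergence is uniform for $|\operatorname{Im}w|\le1$. On this sheet,
$$a=\frac{1-h}F\sim c_1z^{-1/2},\qquad U=\frac PF\sim c_2z^{1/2},\qquad c_1c_2\ne0.$$
This contradicts Lemma 5(2), and completes the proof for irrotational waves.

## 7. The contradiction when $\gamma\ne0$

In this section a *sector* is a set $\{|z|>R,\ |\arg z|<\phi_0\}$. We shrink sectors freely, so that asymptotic estimates may be differentiated. The sign $\approx$ means equality up to an error $O(e^{-c|z|^{1/2}})$.

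### 7.1 Behavior at a pole of $f$

The function $i\gamma f$ is the logarithmic derivative of the meromorphic function $e^{i\gamma\tau}$. So each pole of $f$ is simple, with residue $2/(i\nu)$ for some real $\nu\ne0$. The conjugate pole has the opposite $\nu$.

Near the pole, $e^{i\nu\tau/2}$ is a local coordinate. On a half-plane $\operatorname{Im}(\nu\tau)>C$ we therefore have
$$a=Ae^{i\nu\tau}\big(1+O(e^{i\nu\tau/2})\big),\qquad A\ne0.$$
Work near the ray in this half-plane on which $-i\tau^2>0$. After shifting $\tau$ by a constant, (4.2) gives
$$U\approx-i\tau,\qquad W\approx B+i\tau,\qquad z\approx\zeta-i\tau^2/2 \tag{7.1}$$
for some constants $B,\zeta$. We obtain a branch on a sector, and a sheet over it, with
$$U^2\approx-2i(z-\zeta),\qquad F\approx B-(1+\beta B)U-i\gamma(z-\zeta). \tag{7.2}$$
In particular, $F=-i\gamma z+O(|z|^{1/2})$.

**Lemma 7.** *Let $\varepsilon=\pm1$, and let $F=\varepsilon i\gamma z+O(|z|^{1/2})$ be a branch on a sector. Every component of $\mathcal L$ over this sector contains a sheet over a smaller sector, on which*
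$$W^2\sim-2i(2+\varepsilon)z,\qquad P\sim-2i\varepsilon z,\qquad aW\to1+\varepsilon .$$

*Proof.* Substituting $P=(W-F)/\beta$ into (5.2) gives
$$G=\beta(W-t_1(z))(W-t_2(z)),\qquad t_1\sim-t_2,\qquad t_1^2\sim-2i(2+\varepsilon)z .$$
By (4.2), $iPW_z=G-W$. Put $\xi=W-t_1(z)$. Using $\partial_zt_1\sim t_1/(2z)$, we find
$$iP\xi_z=\beta\xi^2+\gamma t_1(1+o(1))\,\xi-t_1(1+\varepsilon+o(1)),$$
with errors depending only on $z$. Hence
$$\frac{dz}{d\xi}=\frac{iP}{\beta(\xi-\xi_1(z))(\xi-\xi_2(z))},\qquad \xi_1\to\xi_*:=\frac{1+\varepsilon}\gamma,\qquad \xi_2\sim t_2-t_1. \tag{7.3}$$

**Claim.** Take any sequence of points of $\mathcal L$ with $z\to\infty$ in a smaller sector and $W=O(|z|^2)$. At each point, label the roots so that $t_1$ is the nearer one to $W$. Then $\xi\to\xi_*$.

Suppose instead that $|\xi-\xi_*|\ge\epsilon>0$ along a subsequence. From each point, move $\xi$ straight toward $\xi_*$ until $|\xi-\xi_*|=\epsilon$. This segment lies in the half-plane of points nearer to $0$ than to the initial value of $t_2-t_1$. As long as $z$ has changed by at most $|z|^{3/4}$, we therefore have
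$$|\xi-\xi_2|\ge c(|\xi|+|z|^{1/2}),\qquad |P|\le C(|\xi|+|z|).$$
By (7.3), $|dz/d\xi|\le C|z|^{1/2}/|\xi-\xi_*|$. The total change in $z$ is $O(|z|^{1/2}\log|z|)$, so the motion can be completed.

After this, we can move $\xi$ along any fixed path in $\mathbb C\setminus\{\xi_*\}$, changing $z$ by only $O(|z|^{1/2})$.

If $\varepsilon=1$, move to $\xi=0$. There $G=0$ and $W=t_1\ne0$, contradicting Lemma 5(1).

If $\varepsilon=-1$, then $\xi_*=0$. Put $\xi=e^{2iw}$, with $w$ in a fixed complex neighborhood of $[0,2\pi]$. Since $d\tau=W\,dz/P$ and $a=G/W^2$, we have uniformly
$$\frac{d\tau}{dw}=-\frac2\gamma+o(1),\qquad \frac1f=\rho\,e^{iw}(1+o(1)).$$
Here $\rho\ne0$ is independent of $w$ and tends to zero along the sequence. Therefore
$$\sigma(w)-\sigma(0)=\frac{2i\rho}\gamma\big(e^{iw}-1+o(1)\big).$$
By Hurwitz's theorem, $\sigma$ returns to its initial value at some $w=2\pi+o(1)$.

Along the way, $b$ changes by $o(1)$, the factor $f^{1/2}$ varies like $e^{-iw/2}$, and $e^{-i\gamma\tau/2}$ varies like $e^{iw}$. By (4.1), $\psi_-$ is multiplied by $-1+o(1)$. But $\psi_-$ is a single-valued function of $\sigma$. This contradiction proves the claim.

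Now lift the positive real ray to the given component. By (5.1),
$$P_z=-i\beta^2P+i(1-2\beta F-F^2/P).$$
Along the ray, the first term does not change $|P|$. The second is $O(|z|)$ whenever $|P|\ge|F|$. Hence $P$ and $W$ are $O(|z|^2)$.

The claim gives $\xi\to\xi_*$ along the ray, and by continuity the labeling of the roots is eventually fixed. Next, continue from the ray across a smaller sector. For large $|z|$, the claim prevents $|\xi-\xi_*|$ from reaching any fixed $\epsilon>0$. So $\xi\to\xi_*$ uniformly and $P\ne0$, and we obtain a sheet. On it, $W\sim t_1$, $P\sim-F/\beta$, and $aW=G/W\to\gamma\xi_*$. ∎

### 7.2 Finite depth

By Lemma 4, (7.2) and (5.5), there is a branch with $\varepsilon=1$. Lemma 7 gives a sheet with $a\sim2/W\sim c_1z^{-1/2}$ and $U=P/W\sim c_2z^{1/2}$. This contradicts Lemma 5(2).

### 7.3 Infinite depth

Choose a pole with $\gamma\nu>0$, and give the sheet of §7.1 the index $1$. By Lemmas 6 and 7, there is a second sheet over the same branch. It satisfies
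$$P_2\sim P_1,\qquad U_2\sim\pm U_1,\qquad G_2=o(|z|^{1/2}).$$

Suppose $U_2\sim U_1$. Then (5.3) gives $d\log\delta/d\tau_1\to-i\gamma$. Along the ray, $\operatorname{Im}(\gamma\tau_1)\ge c|\tau_1|$. So $\delta$ grows exponentially in $|\tau_1|$, contradicting $\delta=O(z)$. Hence $U_2\sim-U_1$.

**The second sheet also ends at a pole of $f$.** Put $H=F_z+i\gamma$, so that $H_z=O(|z|^{-3/2})$. Differentiating (5.2) gives, on every sheet,
$$UG_z+i\gamma G=W(H+iH_zU^2).$$
On the first sheet $G_1\approx0$, so $H+iH_zU_1^2\approx0$. Consequently
$$U_2\,\partial_zG_2+i\gamma G_2\approx iW_2H_z\,(U_2^2-U_1^2). \tag{7.4}$$

The right side is $O(1)$, and by Cauchy's estimates so is the first term on the left. Thus $G_2=O(1)$. Next, the identity $(U^2)_z=-2i+2iGU/W^2$ gives $U_2^2-U_1^2=O(|z|^{1/2})$. A second use of (7.4) gives $G_2=O(|z|^{-1/2})$.

By Lemma 5(1), $G_2\ne0$. By (5.4), $\sigma_z=O(|z|^{-5/4})$ on the second sheet, which is integrable. So $\sigma$ converges along the ray. Since $a_2\to0$, the limit is a pole of $f$. Both sheets therefore have the form (7.1)–(7.2), with their own constants $\nu_j,A_j,B_j,\zeta_j$.

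**Comparison of the power terms.** The two expressions (7.2) for $F$ must agree, and $U_2\sim-U_1$. The coefficients of $z^{1/2}$, $z^0$ and $z^{-1/2}$ give
$$1+\beta B_2=-(1+\beta B_1),\qquad B_1+i\gamma\zeta_1=B_2+i\gamma\zeta_2,\qquad (1+\beta B_1)(\zeta_1-\zeta_2)=0 .$$
These equations force $B_1=B_2=-1/\beta$ and $\zeta_1=\zeta_2$. In particular, $\tau_2\approx-\tau_1$.

**Comparison of the exponentially small terms.** On either sheet, (5.2) and (4.2) give
$$iHU=aW-1-\beta(U+W),\qquad (U+W)'=ia(U-W).$$
Integrate the second equation from infinity, using (7.1) with $B=-2/\gamma$:
$$\frac{U+W-B}{Ae^{i\nu\tau}}\approx\frac{-2i\tau-B}\nu+\frac2{\nu^2}.$$
Substituting into the first equation, with $r=\gamma/\nu\in\mathbb R$, we obtain
$$\frac H{Ae^{i\nu\tau}}\approx i(1+r)-\frac{2+r+r^2}{\gamma\tau}. \tag{7.5}$$

The function $H$ is the same on both sheets. Since $2+r+r^2>0$, the right side of (7.5) is never exponentially small. Comparing decay rates and using $\tau_2\approx-\tau_1$ gives $\nu_2=-\nu_1$.

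The two versions of (7.5) now force the vectors
$$\big(1+r,\ 2+r+r^2\big)\qquad\text{and}\qquad\big(1-r,\ -(2-r+r^2)\big),\qquad r=\gamma/\nu_1,$$
to be proportional. But their determinant is
$$-(1+r)(2-r+r^2)-(1-r)(2+r+r^2)=-4\neq0.$$

Thus $(*)$ is impossible for every depth and every constant vorticity. This proves Proposition 2, and with it the Theorem. ∎
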